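\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}
\title[Joint ergodicity in nilpotent groups]{Joint ergodicity in nilpotent groups: proof of a conjecture of Bergelson and Leibman}
\author{Claude}
\date{Autonomous unpublished manuscript}

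\begin{abstract}
Let $T_1,\dots,T_d$ be invertible measure preserving transformations that generate a nilpotent group. We show that the averages $\frac1N\sum_{n=1}^N T_1^nf_1\cdots T_d^nf_d$ converge in $L^2$ to $\prod_i\int f_i\,d\mu$ for all bounded $f_1,\dots,f_d$ if and only if $T_1\times\dots\times T_d$ is ergodic and, for all $i\neq j$, the group generated by $\{T_i^{-n}T_j^n:n\in\Z\}$ is ergodic. Bergelson and Leibman proved this for $d=2$ in 2002 and conjectured it for every $d$. We obtain the same criterion when $n$ is replaced by a polynomial $p(n)$. When each transformation has its own polynomial the criterion is known to fail, and we show that it becomes correct once ergodicity of the product is replaced by a test on quasi-eigenfunctions.
\end{abstract}
\maketitle

\section{Introduction}
We study the following property of invertible measure preserving transformations $T_1,\dots,T_d$ of a Lebesgue probability space $(X,\mathcal B,\mu)$. The transformations need not commute. We write $Tf=f\circ T$, and products of transformations are understood as products of these operators.

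\begin{definition}
Let $p_1,\dots,p_d\in\Z[n]$. The tuple $(T_1^{p_1(n)},\dots,T_d^{p_d(n)})$ is \emph{jointly ergodic} if
\begin{equation}\label{je}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N T_1^{p_1(n)}f_1\cdots T_d^{p_d(n)}f_d=\prod_{i=1}^d\int_X f_i\,d\mu\quad\text{in }L^2(\mu)
\end{equation}
for all $f_1,\dots,f_d\in L^\infty(\mu)$. For $d=1$ we call the sequence $T_1^{p_1(n)}$ \emph{ergodic}.
\end{definition}

When $d=1$, von Neumann's theorem says that the sequence $T_1^n$ is ergodic exactly when $T_1$ is. For commuting transformations, Berend and Bergelson \cite{bb} showed that $(T_1^n,\dots,T_d^n)$ is jointly ergodic if and only if $T_1\times\dots\times T_d$ and all $T_i^{-1}T_j$, $i\ne j$, are ergodic.

Beyond the commuting case, the natural setting is that of nilpotent groups. There the limit in \eqref{je} always exists, by a theorem of Walsh \cite{walsh} which does not identify it, while for solvable groups it may fail to exist \cite{bl}. For two transformations, Bergelson and Leibman found the right form of the criterion:

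\begin{theorem}[Theorem B in \cite{bl}]
Suppose that $T_1,T_2$ generate a nilpotent group. Then $(T_1^n,T_2^n)$ is jointly ergodic if and only if $T_1\times T_2$ is ergodic and the group $\langle T_1^{-n}T_2^n:n\in\Z\rangle$ is ergodic.
\end{theorem}

Their argument is specific to two transformations. They conjectured that the next question has a positive answer, and it is listed as open in Kuca's recent survey.

\begin{problem}[Conjecture 5.5 in \cite{bl}; Problem 51 in \cite{kuca}]\label{prob}
Does the same criterion, with one difference group for each pair $i\neq j$, hold for any number of transformations generating a nilpotent group?
\end{problem}

Our main result settles Problem \ref{prob}.

\begin{theorem}\label{intro1}
Let $d\in\N$ and suppose that $T_1,\dots,T_d$ generate a nilpotent group. Then $(T_1^n,\dots,T_d^n)$ is jointly ergodic if and only if
\begin{itemize}
\item[(i)] $T_1\times\dots\times T_d$ is ergodic for $\mu^{\otimes d}$, and
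\item[(ii)] the group $\langle T_i^{-n}T_j^n:n\in\Z\rangle$ is ergodic for all $i\neq j$.
\end{itemize}
\end{theorem}

The group in (ii) is the normal closure of $T_i^{-1}T_j$ in $\langle T_i,T_j\rangle$, so our convention on products does not affect it. To our knowledge, Theorem \ref{intro1} was not known for $d=3$ even in the $2$-step case.

One can ask the same question for polynomial iterates. From now on the $p_i$ are nonconstant and $p_i(0)=0$; a constant term can be absorbed into $f_i$. Condition (ii) then becomes
\begin{equation}\label{diff}
\text{the group }\langle T_i^{-p_i(n)}T_j^{p_j(n)}:n\in\Z\rangle\text{ is ergodic for all }i\neq j.
\end{equation}
For commuting transformations, criteria of Berend--Bergelson type were proved by Donoso, Koutsogiannis and Sun \cite{dks} for a common polynomial, by Frantzikinakis and Kuca \cite{fku1,fku2} for arbitrary $p_i$, and by Koutsogiannis, Kuca and Sun \cite{kks} for polynomials with values in $\Z^D$. The last paper also treats $2$-step nilpotent groups and polynomials of distinct degrees. We extend the theorem of \cite{dks} to all nilpotent groups:

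\begin{theorem}\label{intro2}
Suppose that $T_1,\dots,T_d$ generate a nilpotent group and that $p_1=\dots=p_d=p$. Then $(T_1^{p(n)},\dots,T_d^{p(n)})$ is jointly ergodic if and only if the sequence $(T_1\times\dots\times T_d)^{p(n)}$ is ergodic and \eqref{diff} holds.
\end{theorem}

For unequal polynomials the corresponding statement is false, already for $2$-step groups (Theorem 1.14 in \cite{kks}). The method of testing \eqref{je} on eigenfunctions, which works in the commuting setting \cite{fra,fku1}, fails as well (Theorem 1.16 in \cite{kks}). We show that a larger class of test functions repairs it. A function $\phi$ of modulus one is a \emph{quasi-eigenfunction} of $S$ if some iterate of the map $\phi\mapsto S\phi\cdot\bar\phi$ sends it to $1$.

\begin{theorem}\label{intro3}
Suppose that $T_1,\dots,T_d$ generate a nilpotent group. Then $(T_1^{p_1(n)},\dots,T_d^{p_d(n)})$ is jointly ergodic if and only if \eqref{diff} holds and \eqref{je} holds whenever each $f_i$ is a quasi-eigenfunction of a positive power of $T_i$.
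\end{theorem}

Our strategy is taken from Ferr\'e Moragues' work on multicorrelation sequences \cite{fm}, which builds on Frantzikinakis and Kra \cite{fk1} and Host \cite{host}. There, an average is first bounded by a box seminorm in the directions $T_i$ and $T_i^{-1}T_j$. Then one observes (Lemma 3.7 in \cite{fm}) that one direction of the box can be exchanged for any other ergodic direction, and that by the symmetry of the box this can be done for all directions in turn.

Both steps need new arguments in a nilpotent group. For the exchange, the box is no longer symmetric. We restore the symmetry by passing to a larger cube group, at the price of raising the order of the seminorm (Proposition \ref{swap}). These cube groups are due to Host and Kra \cite{hkbook}, and were used for nilpotent actions by Candela and Szegedy \cite{cs}.

For the first step, the van der Corput lemma by itself sees only a part of each difference group, and this part need not be ergodic. We recover the whole group in Proposition \ref{enlarge}, which plays the role that concatenation \cite{tz} and seminorm smoothing \cite{fku1,kks} play for commuting transformations. Its proof combines PET induction \cite{pet,leib98}, Walsh's way of replacing one function by translates of the others \cite{walsh}, and the use of extra variables and extensions as in Tao \cite{tao}, Austin \cite{austin} and Host \cite{host}.

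Section 2 fixes notation and states the known results that we use. Section 3 contains the induction scheme and the exchange of ergodic subgroups. In Section 4 we obtain seminorm control of polynomial correlations, and in Section 5 we deduce Theorems \ref{intro1}, \ref{intro2} and \ref{intro3}.

\section{Preliminaries and Notation}
\subsection{Actions and means}\label{sec:means}
\emph{Actions.} An action of a group $\Gamma$ on a probability space $(Y,\nu)$ is a homomorphism, not necessarily injective, from $\Gamma$ to the integral preserving $*$-automorphisms of $L^\infty(\nu)$. Spaces other than $X$ are not assumed to be Lebesgue spaces. For $H\le\Gamma$ we write $\cI(H)$ for the $\sigma$-algebra of $H$-invariant sets and $P_H$ for the conditional expectation onto it. We put $\Delta_hf=f\cdot h\bar f$, and call $f$ \emph{$1$-bounded} if $\|f\|_\infty\le1$.

We call $H$ \emph{almost ergodic} if $\cI(H)$ is finite modulo null sets. This property passes to conjugates. It also passes to subgroups $H^0$ of finite index: an $H^0$-invariant set of positive measure has at most $[H:H^0]$ translates under $H$, and their union is $H$-invariant, so its measure is bounded below.

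\medskip\noindent
\emph{Means.} Fix a translation invariant mean $\E_n$ on $\ell^\infty(\Z)$. On $\Z^m$ we use the iterated mean $\E_w=\E_{w_1}\cdots\E_{w_m}$. A map $\alpha:\Z^m\to\Z^m$ is \emph{triangular} if each $\alpha(w)_i-w_i$ is an integer valued polynomial in $w_1,\dots,w_{i-1}$. Triangular maps form a group and preserve $\E_w$.

\medskip\noindent
\emph{Adjoining variables.} The bounded maps $V:\Z^m\to L^\infty(\nu)$ form a commutative $C^*$-algebra with the state $V\mapsto\E_w\int V(w)\,d\nu$. Let $Y[m]$ be its spectrum, with the corresponding probability measure. Thus every such $V$ is a bounded function on $Y[m]$, and $L^\infty(\nu)$ is embedded as the constant maps. If $\Gamma$ acts on $Y$, $\gamma:\Z^m\to\Gamma$ is a map and $\alpha$ is triangular, then
\begin{equation}\label{pair}
\big((\gamma,\alpha)V\big)(w)=\gamma(w)V(\alpha(w))
\end{equation}
preserves the state, and so defines an automorphism of $L^\infty(Y[m])$. We multiply pairs by the corresponding rule $(\gamma,\alpha)(\gamma',\alpha')=(\gamma\cdot(\gamma'\circ\alpha),\alpha'\circ\alpha)$, and abbreviate $(\gamma,\id)$ to $\gamma$.

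\subsection{Nilpotent groups}
A \emph{$\cT$-group} is a finitely generated torsion-free nilpotent group. Every finitely generated nilpotent group is a quotient of a $\cT$-group, so it is enough to consider actions of these. The lower central series of $G$ is written $G=G_{(1)}\ge G_{(2)}\ge\cdots$. We use the following standard facts about a $\cT$-group $G$ (see \cite{hall,segal}).

\medskip\noindent
\emph{Coordinates.} Subgroups of $G$ are $\cT$-groups, and $G$ embeds in a group of upper unitriangular integer matrices. It has a central series with infinite cyclic factors. Generators $x_1,\dots,x_m$ of these factors form a \emph{Mal'cev basis}, and $w\mapsto x(w)=x_1^{w_1}\cdots x_m^{w_m}$ is a bijection $\Z^m\to G$. Products and powers are given by polynomials in these coordinates, and left and right translations are triangular.

If $K$ is normal in $G$, then intersecting such a series with $K$ gives a Mal'cev basis of $K$ \emph{adapted to $G$}. In it, the maps $x\mapsto g^{-1}uxg$ of $K$, for $g\in G$ and $u\in K$, are triangular.

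A map $\Z^m\to G$ is \emph{polynomial} if it is a product of maps $w\mapsto g^{p(w)}$, where $g\in G$ and $p$ is an integer valued polynomial. Equivalently, its coordinates are polynomials.

\medskip\noindent
\emph{Subgroups.} The group $G$ has finitely many subgroups of each finite index, and every proper subgroup is properly contained in its normalizer. For $K\le G$, the set $\sqrt K=\{g:g^n\in K\text{ for some }n\ge1\}$ is a subgroup in which $K$ has finite index. A subgroup $D$ is \emph{isolated} if $D=\sqrt D$. In that case every strictly larger subgroup has larger Hirsch length. An isolated subgroup is cut out by linear equations in the rational Lie algebra of $G$. Hence
\begin{equation}\label{dichotomy}
\text{a polynomial map }\Z\to G\text{ lies in }D\text{ either always or only finitely often.}
\end{equation}

\medskip\noindent
\emph{Means on groups.} For bounded $\psi$ on $G$, put $\E_{g\in G}\psi(g)=\E_w\psi(x(w))$. This mean is invariant on both sides, so the mean ergodic theorem gives $\E_{g\in G}\int F\cdot gF'=\int F\cdot P_GF'$ for every action of $G$.

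\subsection{Walsh's theorem}
\begin{theorem}[Theorems 1.1 and 5.1 in \cite{walsh}; see also \cite{zk}]\label{walsh}
Let a $\cT$-group $G$ act on a Lebesgue probability space, let $\gamma_1,\dots,\gamma_r:\Z^m\to G$ be polynomial, and let $f_1,\dots,f_r$ be bounded. Then the averages of $\prod_i\gamma_i(w)f_i$ converge in $L^2$ along every F\o lner sequence in $\Z^m$, to a limit that does not depend on the sequence.
\end{theorem}

We call $w\mapsto\int\prod_i\gamma_i(w)f_i$ a \emph{polynomial correlation}. We use the same name for a function on a $\cT$-group that has this form in Mal'cev coordinates.

\begin{lemma}\label{fubini}
\begin{itemize}
\item[(i)] For a polynomial correlation on $\Z^m$, the means $\E_{w_i}$ may be taken in any order.
\end{itemize}
Now let $\psi$ be a polynomial correlation on a $\cT$-group $Q$.
\begin{itemize}
\item[(ii)] If $\rho:Q'\to Q$ is a surjective homomorphism of $\cT$-groups, then $\E_{Q'}\psi\circ\rho=\E_Q\psi$. In particular, $\E_Q\psi$ does not depend on the Mal'cev basis.
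\item[(iii)] If $Q=AB$ for subgroups $A,B$ with $B$ normal, then $\E_Q\psi=\E_{a\in A}\E_{b\in B}\psi(ab)$.
\item[(iv)] If $\psi\ge0$ and $A\le Q$ has finite index, then $\E_A\psi\le[Q:A]\,\E_Q\psi$.
\end{itemize}
\end{lemma}
\begin{proof}
By Theorem \ref{walsh}, the averages over $w+\{1,\dots,N\}^m$ converge to a constant uniformly in $w$. So all translation invariant means give the same value, which proves (i).

Suppose that $\theta:\Z^m\to Q$ is polynomial and that $\E_w\psi(q\theta(w))$ does not depend on $q\in Q$. Then by (i),
\[\E_w\psi(\theta(w))=\E_q\E_w\psi(q\theta(w))=\E_w\E_q\psi(q\theta(w))=\E_Q\psi.\]
This gives (ii). It also gives (iii), where invariance under $b'\in B$ follows from $b'ab=a(a^{-1}b'a)b$. For (iv), write $\E_Q\psi=\E_{q\in Q}\E_{a\in A}\psi(qa)$ and keep only the terms with $q\in A$, a set of mean $1/[Q:A]$.
\end{proof}

\subsection{The Gowers--Host--Kra seminorms of a subgroup}
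Let a $\cT$-group $G$ act on $X$ and let $H\le G$. As in \cite{hk}, put $\mu_H^{[0]}=\mu$, and let $\mu_H^{[s+1]}$ be the relatively independent square of $\mu_H^{[s]}$ over the sets invariant under the diagonal action of $H$. Write $\mathcal C$ for complex conjugation. For bounded $f_\eps$, $\eps\in\{0,1\}^s$, the mean ergodic theorem gives
\[\langle f_\eps\rangle_{H,s}:=\int\bigotimes_\eps\mathcal C^{|\eps|}f_\eps\,d\mu_H^{[s]}=\E_{h_s\in H}\cdots\E_{h_1\in H}\int\prod_\eps\mathcal C^{|\eps|}h_1^{\eps_1}\cdots h_s^{\eps_s}f_\eps\,d\mu.\]
When all $f_\eps$ equal $f$, this number is denoted by $\sn f_{H,s}^{2^s}$. Thus $\sn f_{H,1}=\|P_Hf\|_2$ and, with $f^{[s]}=\bigotimes_\eps\mathcal C^{|\eps|}f$,
\begin{equation}\label{recursion}
\sn f_{H,s+1}^{2^{s+1}}=\E_{h\in H}\sn{\Delta_hf}_{H,s}^{2^s}=\|P_Hf^{[s]}\|^2_{L^2(\mu_H^{[s]})}.
\end{equation}
Also $\sn{gf}_{gHg^{-1},s}=\sn f_{H,s}$ for $g\in G$. The following familiar properties do not require commutativity.

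\begin{lemma}\label{basic}
Let $H\le H'\le G$ and $s\in\N$.
\begin{itemize}
\item[(i)] $|\langle f_\eps\rangle_{H,s}|\le\prod_\eps\sn{f_\eps}_{H,s}$, and $\sn f_{H,s}\le\sn f_{H,s+1}$.
\item[(ii)] $\sn f_{H',s}\le\sn f_{H,s}$.
\item[(iii)] If $[H':H]<\infty$, then $\sn f_{H,s}\le[H':H]\,\sn f_{H',s+1}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The first inequality is clear for $s=1$. For the inductive step, write the form of order $s+1$ as $\E_h\langle f_{\eps0}\cdot h\bar f_{\eps1}\rangle_{H,s}$. Then apply the inductive hypothesis, H\"older's inequality, and
\[\E_h\sn{f\cdot h\bar f'}_{H,s}^{2^s}=\int P_Hf^{[s]}\cdot\overline{P_Hf'^{[s]}}\,d\mu_H^{[s]}\le\sn f_{H,s+1}^{2^s}\sn{f'}_{H,s+1}^{2^s}.\]
Taking $f_{\eps0}=f$ and $f_{\eps1}=1$ gives the second inequality.

(ii) The case $s=1$ is clear. Since $\|P_{H'}f^{[s]}\|\le\|P_Hf^{[s]}\|$ in $L^2(\mu_{H'}^{[s]})$, we have $\sn f_{H',s+1}^{2^{s+1}}\le\E_{h\in H}\sn{\Delta_hf}_{H',s}^{2^s}$. Now use induction and \eqref{recursion}.

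(iii) The function $\psi(h_1,\dots,h_s)=|\int\Delta_{h_1}\cdots\Delta_{h_s}f\,d\mu|^2$ is a polynomial correlation for the action on $X\times X$. By Cauchy--Schwarz and Lemma \ref{fubini}(iv),
\[\sn f_{H,s}^{2^{s+1}}\le\E_{H^s}\psi\le[H':H]^s\,\E_{H'^s}\psi\le[H':H]^s\sn f_{H',s+1}^{2^{s+1}}.\qedhere\]
\end{proof}

\subsection{Nilsystems}
A \emph{nilmanifold} is a quotient $Y$ of a nilpotent Lie group $\mathsf N$ by a discrete cocompact subgroup. Together with Haar measure and a translation by an element of $\mathsf N$, it is a \emph{nilsystem}. For connected $Y$ we put $Y^{\rm ab}=[\mathsf N^\circ,\mathsf N^\circ]\backslash Y$, where $\mathsf N^\circ$ is the identity component of $\mathsf N$.

\begin{theorem}[Host--Kra \cite{hk}]\label{hk}
An ergodic system $(X,\mathcal B,\mu,T)$ has a factor $\mathcal Z_\infty(T)$, which is an inverse limit of ergodic nilsystems, such that $\sn f_{\langle T\rangle,s}=0$ for all $s$ whenever $f\in L^\infty(\mu)$ is orthogonal to $L^2(\mathcal Z_\infty(T))$.
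\end{theorem}

\begin{theorem}\label{nil}
\begin{itemize}
\item[(i)] \textup{(See \cite{leib05,hkbook}.)} An ergodic nilsystem $(Y,\tau)$ is uniquely ergodic. If $Y$ has $r$ connected components, then $\tau$ permutes them cyclically, and each is an ergodic nilsystem under $\tau^r$. If $r=1$, then $\tau$ is totally ergodic.
\item[(ii)] \textup{(Frantzikinakis--Kra \cite{fk2}.)} Let $(Y,\tau)$ be a connected ergodic nilsystem. Then $(Y^{\rm ab},\tau)$ is topologically isomorphic to a unipotent affine map of a torus. For every nonconstant $p\in\Z[n]$ and every $y\in Y$, the sequence $\tau^{p(n)}y$ is equidistributed in $Y$.
\item[(iii)] \textup{(Leibman \cite{leib05}.)} Let $Y$ be connected, $\tau_i\in\mathsf N$, $q_i\in\Z[n]$ and $y\in Y$. Then $\tau_1^{q_1(n)}\cdots\tau_d^{q_d(n)}y$ is equidistributed in $Y$ if and only if its image is equidistributed in $Y^{\rm ab}$.
\end{itemize}
\end{theorem}

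\section{Technical results}
We first check that adjoining variables keeps us among nilpotent groups. We then set up one induction scheme, which will be used three times, and prove that ergodic subgroups can be exchanged in the seminorms.

\subsection{Groups of polynomial pairs}
\begin{lemma}\label{nilpotent}
Let $\Gamma$ be a $\cT$-group and $m,c\in\N$.
\begin{itemize}
\item[(i)] Finitely many pairs $(\gamma,\alpha)$, with $\gamma:\Z^m\to\Gamma$ polynomial and $\alpha$ triangular, generate a $\cT$-group.
\item[(ii)] The translations of $\Z^m$ and the maps $g^{p(w)}$, with $g\in\Gamma$, $p\in\Z[w]$ and $\deg p\le c$, generate a $\cT$-group. Its class is bounded in terms of $\Gamma$ and $c$, independently of $m$.
\end{itemize}
\end{lemma}
\begin{proof}
Realize $\Gamma$ by upper unitriangular $N\times N$ integer matrices. The pairs then act on column vectors $v\in\Q[w]^N$ by formula \eqref{pair}. Assign positive integer degrees to $w_1,\dots,w_m$, one after another, so that $\alpha(w)_i-w_i$ has smaller degree than $w_i$ for every generator. Choose $B\in\N$ so that, for $a<b$, the $(a,b)$ entry of every generator has degree less than $B(b-a)$. Define the height of $v$ as $\max_a(\deg v_a+Ba)$. For each generator, $(\gamma,\alpha)v-v$ has smaller height than $v$.

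Let $W=BN+\max_i\deg w_i$. The integer valued vectors of height at most $W$ form a lattice of finite rank. Our group acts faithfully on this lattice, which contains the constant integer vectors and their multiples by each $w_i$. It acts trivially on the factors of the filtration by height. So it is a group of unitriangular integer matrices, of class at most $W$.

In case (ii) we can take $\deg w_i=1$ and $B=c+1$, because $g^p=\sum_j\binom pj(g-1)^j$.
\end{proof}

\subsection{The induction scheme}
Let $\Lambda$ be a group with a central series $\Lambda=\Lambda_1\ge\dots\ge\Lambda_{c+1}=\{1\}$, so that $[\Lambda,\Lambda_j]\le\Lambda_{j+1}$. For tuples $a,b\in\Lambda^e$, let $\lev(a,b)$ be the largest $j\le c+1$ such that $a\equiv b$ modulo $\Lambda_j$ in every coordinate.

A \emph{move} changes a finite set $S\subset\Lambda^e$ as follows. We choose $a\in S$, and $a$ is deleted. Then for each $b\in S\setminus\{a\}$, a tuple
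\[\kappa_b\,b\,\kappa_b^{-1},\qquad\kappa_b\in\Lambda_{\lev(a,b)},\]
is added, where we have no control over $\kappa_b$. Before the $\kappa_b$ are given, $\Lambda$ may be replaced by a larger group $\Lambda'$ having a central series of the same length with $\Lambda_j'\cap\Lambda=\Lambda_j$. The next lemma is a form of PET induction.

\begin{lemma}\label{game}
We can choose our moves so that the empty set is reached after a number of moves bounded in terms of $|S|$ and $c$.
\end{lemma}
\begin{proof}
For $a\in S$, let $n_j$ be the number of classes modulo $\Lambda_{j+1}$ met by the tuples $b\in S$ with $\lev(a,b)=j$. Call $(n_1,\dots,n_c)$ the weight of $(S,a)$. Make a move at $a$. If $S=\{a\}$ we are finished. Otherwise, choose $a'\in S\setminus\{a\}$ with $j=\lev(a,a')$ maximal, and let $S'$ be the new set.

The tuple added for $b$ is congruent to $b$ modulo $\Lambda_{\lev(a,b)+1}$. So the weight $(n_1',\dots,n_c')$ of $(S',a')$ has $n_i'=n_i$ for $i<j$. Also $n_j'=n_j-1$, since the class of $a$ modulo $\Lambda_{j+1}$ is now empty and the class of $a'$ is no longer counted. We make the next move at $a'$.

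Thus the weight decreases lexicographically at each move. Since $|S'|\le2|S|$, only finitely many weights are possible for $(S',a')$. Induction on the weight therefore gives a bound that depends only on the weight and on $|S|$, and the entries of the weight are at most $|S|$.
\end{proof}

Our first use of it removes invariant functions from an integral. Let a $\cT$-group $\Lambda$ of class at most $c$ act on $(Y,\nu)$. Let $L_1,\dots,L_r\le\Lambda$, where $r\geq1$, and let $\mathcal L$ be the set of their conjugates. Fix any invariant mean on each $L\in\mathcal L$, and define
\[\cN_0(F)=\Big|\int F\,d\nu\Big|,\qquad\cN_{j+1}(F)=\sup_{L\in\mathcal L}\E_{l\in L}\,\cN_j(\Delta_lF).\]

\begin{lemma}\label{eliminate}
There is $t=t(r,c)$ such that, if $F,V_1,\dots,V_r$ are $1$-bounded and each $V_i$ is $L_i$-invariant, then $|\int FV_1\cdots V_r\,d\nu|^{2^t}\le\cN_t(F)$.
\end{lemma}
\begin{proof}
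We have $\cN_j(F)^2\le\cN_{j+1}(F)$. For $j=0$ this follows from $|\int F|^2\le\|P_LF\|_2^2=\E_l\int\Delta_lF$, and for larger $j$ from induction and Cauchy--Schwarz. So the desired inequality holds for every $t$ when no functions $V_i$ are present.

Label each $V_i$ by a tuple that generates $L_i$, all tuples having the same length. Here and below, functions with the same label are multiplied together. We obtain functions $V_b$ indexed by a set $S$ of tuples, and we use the lower central series of $\Lambda$.

Let $a\in S$, let $L$ be the group generated by $a$, and put $R=F\prod_{b\ne a}V_b$. Then
\[\Big|\int V_aR\,d\nu\Big|^2\le\|P_LR\|_2^2=\E_{l\in L}\int\Delta_lF\cdot\prod_{b\neq a}\big(V_b\cdot l\bar V_b\big)\,d\nu.\]
Write $l=u(a)$ for a group word $u$, and put $\kappa_b=u(a)u(b)^{-1}\in\Lambda_{\lev(a,b)}$. The function $l\bar V_b=\kappa_b\bar V_b$ is fixed by $\kappa_bb\kappa_b^{-1}$, and this tuple generates a member of $\mathcal L$. So for each $l$ the labels have undergone a move, and $F$ has been replaced by $\Delta_lF$. The lemma follows from Lemma \ref{game} and Jensen's inequality, by induction on the number of moves that remain.
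\end{proof}

\subsection{Exchanging ergodic subgroups}
The next two results are our nilpotent substitute for Lemma 3.7 in \cite{fm}. In both, $G$ is a $\cT$-group acting on $X$.

\begin{lemma}\label{onestep}
Let $H\le H'\le G$ satisfy $[H',H']\le H$ and $\cI(H)=\cI(H')$. For every $s\in\N$ there is $t\in\N$ such that $\sn f_{H,s}^{2^s}\le\sn f_{H',t}$ for all $1$-bounded $f$.
\end{lemma}
\begin{proof}
Put $\eta=\sn f_{H,s}^{2^s}$. Let $H_0=H_1=H$, and $H_j=H'_{(j)}$ for $j\ge2$. Let $\mathcal P_m$ be the group of maps $\Z^m\to H$ generated by all $h^{p(y)}$ with $h\in H_j$, $p\in\Z[y]$ and $\deg p\le j$. By Lemma \ref{nilpotent}(ii) it is a $\cT$-group.

\medskip\noindent
\emph{Step 1: a lower bound along every $q\in\mathcal P_m$.} Let $Y$ be obtained from $X$ by adjoining the Mal'cev coordinates of $(h_1,\dots,h_s)\in H^s$ as variables. The group $\Gamma=H\times H^s$ acts on $Y$ by
\[\big((k;k_1,\dots,k_s)V\big)(h_1,\dots,h_s)=kV(k_1^{-1}h_1,\dots,k_s^{-1}h_s).\]
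Put $V_i=h_i\,\overline{\Delta_{h_{i+1}}\cdots\Delta_{h_s}f}$. Then $\Delta_{h_1}\cdots\Delta_{h_s}f=fV_1\cdots V_s$, so $\eta=\int_YfV_1\cdots V_s$. For $k\in H$ we have $(k;1,\dots,1)V_i=\kappa_i(k)V_i$, where $\kappa_i(k)=(1;1,\dots,k^{-1},\dots,1)$ has $k^{-1}$ in place $i$.

Fix $m$ and $q\in\mathcal P_m$. Applying $(q(y);1,\dots,1)$ to the integrand and taking the mean in $y\in\Z^m$ gives
\[\eta=\int_{Y[m]}FW_1\cdots W_s,\qquad F(y)=q(y)f,\quad W_i(y)=\kappa_i(q(y))V_i.\]
Let $\Sigma\cong\Z^m$ be the group of translations of $y$. The function $W_i$ is invariant under the conjugate $L_i$ of $\Sigma$ by the map $\kappa_i\circ q$. By Lemma \ref{nilpotent}(ii), the group $\Lambda$ generated by $\Sigma$ and these maps has class bounded independently of $q$ and $m$.

The maps $\kappa_i\circ q$ act trivially on functions that do not depend on $h_1,\dots,h_s$. On such functions, every conjugate of $L_i$ in $\Lambda$ therefore acts as $\Sigma$ does, and we give it the mean of $\Z^m$. Lemma \ref{eliminate}, followed by one more use of Cauchy--Schwarz and of $|\int F'|^2\le\|P_\Sigma F'\|_2^2$, yields
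\begin{equation}\label{lower}
\eta^{2^t}\le\E_{v_t\in\Z^m}\cdots\E_{v_1\in\Z^m}\int_{Y[m]}\Delta_{v_1}\cdots\Delta_{v_t}F,
\end{equation}
where $t$ does not depend on $f$, $q$ or $m$.

\medskip\noindent
\emph{Step 2: passing to a cube group.} For $J\subset\{1,\dots,t\}$ and $h\in G$, let $h^{[J]}\in G^{\{0,1\}^t}$ have entry $h$ at those $\eps$ with $\eps_i=1$ for all $i\in J$, and entry $1$ elsewhere. Let $Q$ be generated by all $h^{[J]}$ with $h\in H_{|J|}$. For $g\in G^{\{0,1\}^t}$ put
\[\psi(g)=\int_X\prod_\eps\mathcal C^{|\eps|}g_\eps f\,d\mu.\]
We claim that
\begin{equation}\label{cube}
\eta^{2^t}\le|\E_Q\psi|.
\end{equation}
Take $m=t\ell$, and split the standard basis of $\Z^m$ into sets $E_1,\dots,E_t$ of size $\ell$. For any bounded $F'$,
\[\E_v\int\Delta_vF'=\|P_\Sigma F'\|_2^2\le\frac1{\ell^2}\sum_{e,e'\in E_i}\int\Delta_{e'-e}F',\]
since the right side is the squared norm of an average of translates of $F'$. Apply this to the innermost mean in \eqref{lower}, move the finite sum to the outside, and repeat, using that the $\Delta_v$ commute. We find that $\eta^{2^t}$ is at most the average, over $e_i,e_i'\in E_i$, of
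\[\E_y\psi(\rho_{y,v}(q)),\qquad\text{where }v_i=e_i'-e_i,\quad\rho_{y,v}(q)=\big(q(y+\eps_1v_1+\dots+\eps_tv_t)\big)_\eps.\]

The homomorphism $\rho_{y,v}$ maps $\mathcal P_m$ into $Q$. Indeed, a polynomial in $\Z[y]$ of degree at most $j$ restricts to an integer combination of the monomials $\prod_{i\in J}\eps_i$ with $|J|\le j$. If all $v_i\ne0$, then $\rho_{y,v}$ is onto, because the affine function $z\mapsto(z-y)\cdot e_i'$ restricts to $\eps_i$. The proportion of choices with some $v_i=0$ is at most $t/\ell$.

Now take the mean over $q\in\mathcal P_m$. By Lemma \ref{fubini}(i) and (ii), we get $\eta^{2^t}\le|\E_Q\psi|+t/\ell$. Letting $\ell\to\infty$ proves \eqref{cube}.

\medskip\noindent
\emph{Step 3: the exchange.} Write $h^{[i]}$ for $h^{[\{i\}]}$. Let $R$ be generated by the $h^{[J]}$ with $|J|\ge2$ and $h\in H_{|J|}$. We have $[h^{[J]},k^{[J']}]=[h,k]^{[J\cup J']}$. So the groups $H'^{[i]}$ normalize $R$, and any two of them commute modulo $R$.

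For $A_1,\dots,A_t\in\{H,H'\}$, let $Q(A_1,\dots,A_t)$ be generated by $R$ and the groups $A_i^{[i]}$. Then $Q=H^{[\emptyset]}Q(H,\dots,H)$ with the second factor normal, and $\psi$ is left invariant under $H^{[\emptyset]}$. By Lemma \ref{fubini}(iii), $\E_Q\psi=\E_{Q(H,\dots,H)}\psi$.

Fix $i$. We have $Q(A_1,\dots,A_t)=A_i^{[i]}B$, where $B$ is the normal subgroup generated by $R$ and the $A_j^{[j]}$, $j\ne i$. For $b\in B$ and $\iota\in\{0,1\}$, put $F_{b,\iota}=\prod_{\eps:\,\eps_i=\iota}\mathcal C^{|\eps|}b_\eps f$. By Lemma \ref{fubini}(i) and (iii),
\[\E_{Q(A_1,\dots,A_t)}\psi=\E_{b\in B}\E_{h\in A_i}\int F_{b,0}\cdot hF_{b,1}\,d\mu=\E_{b\in B}\int F_{b,0}\cdot P_{A_i}F_{b,1}\,d\mu.\]
Since $P_H=P_{H'}$, this number does not depend on $A_i$. We may therefore change the $A_i$ from $H$ to $H'$ one at a time. Using Lemma \ref{fubini} again,
\[\E_Q\psi=\E_{r\in R}\,\E_{h_1,\dots,h_t\in H'}\,\psi\big(h_1^{[1]}\cdots h_t^{[t]}r\big)=\E_{r\in R}\langle r_\eps f\rangle_{H',t}.\]
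Each $r_\eps$ lies in $H'$, so Lemma \ref{basic}(i) gives $|\E_Q\psi|\le\sn f_{H',t}^{2^t}$. Together with \eqref{cube}, this proves the lemma.
\end{proof}

\begin{proposition}\label{swap}
Let $H\le G$ be almost ergodic. For all $s\in\N$ and $\delta>0$ there are $s'\in\N$ and $\delta'>0$ such that every $1$-bounded $f$ with $\sn f_{H,s}\ge\delta$ has $\sn f_{G,s'}\ge\delta'$. The same $s',\delta'$ work for all conjugates of $H$.
\end{proposition}
\begin{proof}
Let $S$ be the group of all $g\in G$ that fix each set in $\cI(H)$. Then $H\le S$ and $\cI(S)=\cI(H)$. The normalizer of $S$ permutes the finitely many atoms of $\cI(S)$, so $S$ has finite index in its normalizer.

We claim that $\sqrt S=G$, so that $[G:S]<\infty$. If not, some $g\notin\sqrt S$ normalizes $\sqrt S$. It permutes the finitely many subgroups of $\sqrt S$ of index $[\sqrt S:S]$. So a power of $g$ normalizes $S$, and a further power lies in $S$, a contradiction.

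The groups $HS_{(j)}$ form a finite chain from $S$ down to $H$. They all have the same invariant sets, and the commutator subgroup of $HS_{(j)}$ lies in $HS_{(j+1)}$. Apply Lemma \ref{onestep} along this chain, and then Lemma \ref{basic}(iii) to $S\le G$. The last assertion follows from $\sn{gf}_{gHg^{-1},s}=\sn f_{H,s}$ and $\sn{gf}_{G,s'}=\sn f_{G,s'}$.
\end{proof}

\section{Seminorm control when the difference groups are ergodic}
\subsection{Enlarging invariance groups}
Suppose that a $K_0$-invariant function correlates with a product of $K_i$-invariant functions. We will show that it also correlates, in a suitable extension, with a product of functions that are each essentially invariant under one of the groups $\langle K_0,K_i\rangle$. No subgroup is assumed to be normal.

\begin{definition}
Let a $\cT$-group $G$ act on $(Y,\nu)$. A \emph{cover} consists of a $\cT$-group $\Gamma$ acting on a probability space $(Y',\nu')$, a surjective homomorphism $\pi:\Gamma\to G$, and an integral preserving inclusion of $*$-algebras $L^\infty(\nu)\subset L^\infty(\nu')$, such that $\gamma f=\pi(\gamma)f$ for $\gamma\in\Gamma$ and $f\in L^\infty(\nu)$. Let $D\le G$ be isolated and $U\in L^\infty(\nu')$.
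\begin{itemize}
\item $U$ has \emph{type $D$} if $\pi(\Stab U)$ contains a finite index subgroup of $D$.
\item $U$ is \emph{transverse to $D$} if it is fixed by some $g\in\Gamma$ with $\pi(g)\notin D$.
\end{itemize}
\end{definition}

A second cover is \emph{larger} if it contains $\Gamma$ and $L^\infty(\nu')$, compatibly with the action, the integral and $\pi$. Both properties persist in larger covers. A function of type $D'$ has type $D$ for every isolated $D\le D'$. It is transverse to every isolated $D$ that does not contain $D'$.

\begin{lemma}\label{upgrade}
Let $D\le G$ be isolated. In some cover, let $\Phi$ be a finite product of functions of type $D$, and let $\Psi$ be a finite product of functions transverse to $D$. Suppose that $\int\Phi\Psi\neq0$. Then in a larger cover there is a finite product $\Phi'$ of functions, each having a type that strictly contains $D$, with $\int\Phi'\Psi\ne0$.
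\end{lemma}
\begin{proof}
Let $M$ be the normalizer of $D$ in $G$. Choose a characteristic subgroup $K$ of finite index in $D$ that lies in $\pi(\Stab U)$ for every factor $U$ of $\Phi$. Then $K$ is normal in $M$. Let $x_1,\dots,x_e$ be a Mal'cev basis of $K$ adapted to $M$.

Label each factor of $\Phi$ by a tuple $b\in\Gamma^e$ whose entries fix it and satisfy $\pi(b_i)=x_i$. Thus $\Phi=\prod_{b\in S}U_b$ for a finite set $S$ of tuples. We measure levels in a subgroup $\Lambda\le\Gamma$ containing their entries. At the start $\Lambda=\Gamma$, with its lower central series.

Given $a\in S$, we will perform a move at $a$ in a larger cover, keeping the integral nonzero. Besides the new labelled factors, the integrand will acquire only factors whose types strictly contain $D$. These are transverse to $D$, so they can be counted as part of $\Psi$ in later moves. By Lemma \ref{game}, this proves the lemma.

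Let $L$ be generated by $a$, and put $\Phi_0=\prod_{b\ne a}U_b$ and $R=\Phi_0\Psi$. Since $\int U_aR\ne0$, the $L$-invariant function $V=\overline{P_LR}$ satisfies
\[\int V\Phi_0\Psi=\|P_LR\|_2^2\neq0.\]

\medskip\noindent
\emph{Step 1: moving the transverse directions into $M$.} We claim that for every $j\ge1$ there is a finite product $\Psi_j$ with $\int V\Phi_0\Psi_j\ne0$, each factor of which is fixed by some $g\in\Gamma$ with $\pi(g)\in MG_{(j)}\setminus D$. We label the factor by $g$.

Take $\Psi_1=\Psi$, and suppose that $\Psi_j$ is given. Call a label $g$ \emph{near} if $\pi(g)\in MG_{(j+1)}$, and \emph{far} otherwise. Note that $MG_{(j+1)}$ is normal in $MG_{(j)}$. Let $U$ be the factor with a far label $g$, and write $\Psi_j=U\Theta$. Then $P_{\langle g\rangle}(V\Phi_0\Theta)\neq0$. By the mean ergodic theorem there are infinitely many $h\in\Z$ with
\[\int V\Phi_0\cdot\Theta\cdot g^h\,\overline{V\Phi_0\Theta}\neq0.\]
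We replace $\Psi_j$ by $\Theta\cdot g^h\overline{V\Phi_0\Theta}$ for one such $h$, chosen outside the finite exceptional sets below. There are three kinds of new factors.
\begin{itemize}
\item The translate of a factor of $\Theta$ with far label $g'$ gets the label $g^hg'g^{-h}$, which is far. It equals $\kappa g'\kappa^{-1}$ with $\kappa=g^hg'^{-h}\in\Gamma_{(\lev(g,g'))}$, where levels refer to the lower central series of $\Gamma$.
\item The translate of a factor of $\Theta$ with near label $g'$ gets the near label $g^hg'g^{-h}$. Its projection is outside $D$ for $h=0$, and so for all but finitely many $h$, by \eqref{dichotomy}.
\item The translate of $\bar U_b$ is fixed by each $g^hb_ig^{-h}$, and the translate of $\bar V$ by each $g^ha_ig^{-h}$. These elements project to $\pi(g)^hx_i\pi(g)^{-h}\in MG_{(j+1)}$. If these projections were in $D$ for all $i$ and $h$, then $\pi(g)$ would normalize $\sqrt K=D$, which is false. By \eqref{dichotomy}, some $i$ therefore provides a near label with projection outside $D$, for all but finitely many $h$.
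\end{itemize}
So the set of far labels has undergone a move. By Lemma \ref{game} we can remove all far labels, which gives $\Psi_{j+1}$.

For large $j$ we obtain a product $\Psi'$ with $\int V\Phi_0\Psi'\ne0$, all of whose labels project into $M\setminus D$.

\medskip\noindent
\emph{Step 2: replacing $U_a$.} The tuple $a$, followed by a Mal'cev basis of $L\cap\ker\pi$ adapted to $L$, is a Mal'cev basis of $L$. Write it as $u_1(a),\dots,u_m(a)$ for group words $u_i$. For $b\in S$ and $w\in\Z^m$, put
\[l_b(w)=u_1(b)^{w_1}\cdots u_m(b)^{w_m}.\]
Then $\pi(l_b(w))=x(w):=x_1^{w_1}\cdots x_e^{w_e}$ for every $b\in S$. Conjugating the integral from Step 1 and using the mean ergodic theorem, we get
\begin{equation}\label{replace}
0\ne\int R\cdot P_L\overline{\Phi_0\Psi'}=\E_w\int\Phi_0\Psi\cdot l_a(w)\overline{\Phi_0}\cdot l_a(w)\overline{\Psi'}.
\end{equation}
The right side is an integral over $Y'[m]$. Its integrand is the original one with $U_a$ removed and two kinds of new factors inserted.

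\medskip\noindent
\emph{Step 3: the new factors.} For $b\neq a$, let $\kappa_b(w)=l_a(w)l_b(w)^{-1}$. This polynomial map takes values in $\Lambda_{\lev(a,b)}\cap\ker\pi$. The factor $l_a(w)\bar U_b=\kappa_b(w)\bar U_b$ is fixed by the tuple $\kappa_bb\kappa_b^{-1}$, whose entries project to $x_1,\dots,x_e$ for every $w$.

Next let $U$ be a factor of $\Psi'$ with label $g$, and put $\hat U(w)=l_a(w)\bar U$. Let $z\in K$ and $g_*\in\{1,g\}$. Since $\pi(g_*)\in M$, there is a triangular map $\alpha$, leaving $w_{e+1},\dots,w_m$ unchanged, such that
\[x(\alpha(w))=\pi(g_*)^{-1}z^{-1}x(w)\pi(g_*).\]
Put $\gamma(w)=l_a(w)\,g_*\,l_a(\alpha(w))^{-1}$. Then
\begin{equation}\label{symmetry}
(\gamma,\alpha)\hat U=\hat U\qquad\text{and}\qquad\pi(\gamma(w))=z\,\pi(g_*)\quad\text{for all }w.
\end{equation}

Let $\Gamma'$ be generated by $\Gamma$, the maps $\kappa_b$, and the pairs in \eqref{symmetry} with $(z,g_*)=(x_i,1)$ or $(1,g)$, for all factors $U$ of $\Psi'$. By Lemma \ref{nilpotent}(i) it is a $\cT$-group. For every $(\gamma,\alpha)\in\Gamma'$ the map $\pi\circ\gamma$ is constant, and its value extends $\pi$ to a homomorphism $\Gamma'\to G$. So the action of $\Gamma'$ on $Y'[m]$ is a larger cover.

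By \eqref{symmetry}, each $\hat U$ has type $\sqrt{\langle K,\pi(g)\rangle}$, which strictly contains $D$. Finally, let $\Lambda'_j$ consist of the elements $(\gamma,\id)\in\Gamma'$ such that $\gamma$ takes values in $\Lambda_j$. This is a central series of $\Lambda'=\Lambda'_1$ of the same length as before, with $\Lambda'_j\cap\Lambda=\Lambda_j$. Hence \eqref{replace} is the required move.
\end{proof}

\begin{proposition}\label{enlarge}
Let a $\cT$-group $G$ act on $(Y,\nu)$, and let $K_0,\dots,K_d\le G$. Suppose that $U_i\in L^\infty(\nu)$ is $K_i$-invariant for each $i$, and that $\int U_0U_1\cdots U_d\,d\nu\ne0$. Then in some cover there are bounded functions $V_1,\dots,V_r$ with $\int U_0V_1\cdots V_r\neq0$, each of which has type $\sqrt{\langle K_0,K_i\rangle}$ for some $1\le i\le d$.
\end{proposition}
\begin{proof}
We keep a nonzero integral of $U_0$ times a finite product. Each factor of the product has an assigned type that contains one of $K_1,\dots,K_d$. At the start, $U_i$ is assigned $\sqrt{K_i}$. Call a type \emph{bad} if it does not contain $K_0$. We are finished when no assigned type is bad.

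Otherwise, let $D$ be a bad assigned type of least Hirsch length. Let $\Phi$ be the product of the factors to which $D$ is assigned. Neither $K_0$ nor any other assigned type is contained in $D$. So $U_0$ and all the other factors are transverse to $D$, and Lemma \ref{upgrade} replaces $\Phi$ by factors whose types strictly contain $D$.

Consider the vector that lists the number of distinct bad assigned types of each Hirsch length, from $0$ up to that of $G$. It has decreased lexicographically, so the process stops.
\end{proof}

\subsection{The seminorm estimate}
We now combine Propositions \ref{swap} and \ref{enlarge}.

\begin{theorem}\label{control}
Let a $\cT$-group $G$ act on $X$. Let $g_1,\dots,g_d:\Z\to G$ be polynomial with $g_i(0)=1$, and suppose that each group $H_i=\langle g_i(n):n\in\Z\rangle$ is almost ergodic. If $f_0,\dots,f_d\in L^\infty(\mu)$ and $\sn{f_0}_{G,s}=0$ for all $s$, then
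\[\E_n\int_Xf_0\cdot g_1(n)f_1\cdots g_d(n)f_d\,d\mu=0.\]
\end{theorem}
\begin{proof}
Suppose that the mean is not zero. We may assume that $f_0$ is $1$-bounded. On $Y=X[1]$, let $(\sigma V)(n)=V(n+1)$. By Lemma \ref{nilpotent}(i), $\sigma$ and the maps $g_i$ generate a $\cT$-group $\mathcal G$. The function $f_0$ is invariant under $K_0=\langle\sigma\rangle$, and $U_i(n)=g_i(n)f_i$ is invariant under $K_i=g_iK_0g_i^{-1}$. Our assumption says that $\int_Yf_0U_1\cdots U_d\ne0$.

The group $\langle K_0,K_i\rangle$ contains the group $B_i$ generated by the maps
\[g_i\sigma^hg_i^{-1}\sigma^{-h}:\ n\mapsto g_i(n)g_i(n+h)^{-1},\qquad h\in\Z.\]
For every $n$, evaluation at $n$ maps $B_i$ onto $H_i$.

Apply Proposition \ref{enlarge} to $\mathcal G$. We get a cover and $1$-bounded functions $V_1,\dots,V_r$ with $\int f_0V_1\cdots V_r\ne0$. Each $V_b$ is invariant under a subgroup $L_b$ such that $\pi(L_b)$ has finite index in some $B_i$. By adding the constant function $1$ we may assume that $r\ge1$. Lemma \ref{eliminate}, applied in the group $\Lambda=\langle L_1,\dots,L_r\rangle$, gives
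\begin{equation}\label{positive}
\cN_t(f_0)>0\quad\text{for some }t.
\end{equation}

For $l\in\Lambda$, the element $\pi(l)$ is a polynomial map $\Z\to G$, whose values we denote by $l(n)$. For $L\in\mathcal L$ put $L(n)=\{l(n):l\in L\}$. This group is conjugate in $G$ to a subgroup of some $H_i$, of index bounded independently of $L$ and $n$. So the groups $L(n)$ are almost ergodic and fall into finitely many conjugacy classes. Proposition \ref{swap} therefore applies to all of them with common constants.

Call $F$ a \emph{polynomial product} if $F(n)$ is a finite product of terms $\gamma(n)\phi$, with $\gamma:\Z\to G$ polynomial and $\phi\in L^\infty(\mu)$ $1$-bounded. This class is preserved by $\Delta_l$ for $l\in\Lambda$. We claim that for all $j\ge0$ and $\delta>0$ there are $s\in\N$ and $\delta'>0$ such that every polynomial product satisfies
\begin{equation}\label{claim}
\cN_j(F)\ge\delta\quad\Longrightarrow\quad\E_n\sn{F(n)}_{G,s}^{2^s}\ge\delta'.
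\end{equation}
For $j=0$ take $s=1$ and $\delta'=\delta^2$.

Suppose that the claim holds for $j$, and let $\cN_{j+1}(F)\ge\delta$. For some $L\in\mathcal L$, the set of $l\in L$ with $\cN_j(\Delta_lF)\ge\delta/4$ has mean at least $\delta/4$. So there are $s$ and $\delta_1>0$, independent of $F$, with
\[\delta_1\le\E_{l\in L}\E_n\sn{\Delta_{l(n)}F(n)}_{G,s}^{2^s}.\]
The right side is the mean of a polynomial correlation on $L\times\Z\times G^s$. By Lemma \ref{fubini}(i) and (ii), and then Lemma \ref{basic}(ii) and \eqref{recursion}, it equals
\[\E_n\E_{h\in L(n)}\sn{\Delta_hF(n)}_{G,s}^{2^s}\le\E_n\sn{F(n)}_{L(n),s+1}^{2^{s+1}}.\]
Hence $\sn{F(n)}_{L(n),s+1}\ge\delta_1/2$ on a set of $n$ of mean at least $\delta_1/2$. Applying Proposition \ref{swap} for these $n$ proves the claim for $j+1$.

Finally, \eqref{positive} and \eqref{claim} with $F=f_0$ give $\sn{f_0}_{G,s}>0$ for some $s$, contrary to the hypothesis.
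\end{proof}

\section{Joint ergodicity for transformations generating a nilpotent group}
Throughout this section $T_1,\dots,T_d$ generate a nilpotent group, $\tau=T_1\times\dots\times T_d$, and $p_1,\dots,p_d\in\Z[n]$ are nonconstant with $p_i(0)=0$. The necessity of our conditions follows from the classical arguments (cf. \cite{bb,dks}), which we include for completeness.

\begin{lemma}\label{necessary}
If $(T_1^{p_1(n)},\dots,T_d^{p_d(n)})$ is jointly ergodic, then \eqref{diff} holds. If moreover $p_1=\dots=p_d=p$, then the sequence $\tau^{p(n)}$ is ergodic.
\end{lemma}
\begin{proof}
Let $f$ be bounded and invariant under the group in \eqref{diff}. Then $\int T_i^{p_i(n)}f\cdot T_j^{p_j(n)}\bar f\,d\mu=\int|f|^2\,d\mu$ for all $n$. By \eqref{je} this equals $|\int f\,d\mu|^2$, so $f$ is constant.

For the second statement, note that each $T_i$ is ergodic. By the spectral theorem and Weyl's theorem, the averages of $\tau^{p(n)}F$ tend to $0$ if $F$ is orthogonal to the eigenfunctions of $\tau$. So it suffices to consider $F=\phi_1\otimes\dots\otimes\phi_d$, where $T_i\phi_i=\lambda_i\phi_i$, $|\phi_i|=1$, and some $\lambda_i\ne1$. Its averages tend to $\theta F$, where $\theta$ is the limit of the averages of $(\lambda_1\cdots\lambda_d)^{p(n)}$. By \eqref{je}, $\theta\phi_1\cdots\phi_d=\prod_i\int\phi_i\,d\mu=0$, so $\theta=0$.
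\end{proof}

For sufficiency we use Theorem \ref{control} to pass to nilsystems.

\begin{lemma}\label{reduce}
Suppose that each $T_i$ is ergodic and that \eqref{diff} holds. Suppose also that, for all factor maps $\pi_i:(X,T_i)\to(Y_i,T_i)$ onto nilsystems, the sequence
\begin{equation}\label{orbit}
y_n(x)=\big(T_1^{p_1(n)}\pi_1(x),\dots,T_d^{p_d(n)}\pi_d(x)\big)
\end{equation}
is equidistributed in $Y=Y_1\times\dots\times Y_d$ for almost every $x$. Then $(T_1^{p_1(n)},\dots,T_d^{p_d(n)})$ is jointly ergodic.
\end{lemma}
\begin{proof}
By Theorem \ref{walsh} the limit in \eqref{je} exists, and its integral against $f_0\in L^\infty(\mu)$ is
\[I=\E_n\int_Xf_0\cdot T_1^{p_1(n)}f_1\cdots T_d^{p_d(n)}f_d\,d\mu.\]
We must show that $I=\prod_{i=0}^d\int f_i\,d\mu$. Regard the $T_i$ as the generators of a free nilpotent group $G$ acting on $X$.

Fix $i\ge1$ and apply $T_i^{-p_i(n)}$ to the integrand. Now $f_i$ stands alone, and the other functions are moved by the sequences $T_i^{-p_i(n)}$ and $T_i^{-p_i(n)}T_j^{p_j(n)}$, $j\neq i$. The first sequence generates a finite index subgroup of $\langle T_i\rangle$, which is almost ergodic. The others generate ergodic groups, by \eqref{diff}. If $f_i$ is orthogonal to $L^2(\mathcal Z_\infty(T_i))$, then $\sn{f_i}_{G,s}\le\sn{f_i}_{\langle T_i\rangle,s}=0$ for all $s$, and Theorem \ref{control} gives $I=0$.

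We may therefore assume that each $f_i$, $i\geq 1$, is $\mathcal Z_\infty(T_i)$-measurable. By Theorem \ref{hk} and approximation in $L^2(\mu)$, one function at a time, we may assume further that $f_i=F_i\circ\pi_i$ with $F_i$ continuous on a nilsystem $Y_i$. The formula for $I$ now follows from the equidistribution of \eqref{orbit} and bounded convergence.
\end{proof}

\subsection{Linear iterates}
We can now prove Theorem \ref{intro1}, which we recall.

\begin{theorem}
The tuple $(T_1^n,\dots,T_d^n)$ is jointly ergodic if and only if $\tau$ is ergodic and $\langle T_i^{-n}T_j^n:n\in\Z\rangle$ is ergodic for all $i\ne j$.
\end{theorem}
\begin{proof}
The conditions are necessary by Lemma \ref{necessary}. Conversely, suppose that they hold. Then each $T_i$ is ergodic. In the notation of Lemma \ref{reduce}, the nilsystem $(Y,\tau)$ is a factor of $(X^d,\mu^{\otimes d},\tau)$, so it is ergodic. By Theorem \ref{nil}(i), every orbit in $Y$ is equidistributed, and Lemma \ref{reduce} applies.
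\end{proof}

\subsection{Polynomial iterates}
For $r\in\N$ and $0\le j<r$ we will use the decomposition
\begin{equation}\label{residue}
p_i(rn+j)=p_i(j)+r\,p_{i,j}(n),\qquad p_{i,j}\in\Z[n]\text{ nonconstant}.
\end{equation}
We begin with Theorem \ref{intro2}.

\begin{theorem}
Let $p_1=\dots=p_d=p$. Then $(T_1^{p(n)},\dots,T_d^{p(n)})$ is jointly ergodic if and only if the sequence $\tau^{p(n)}$ is ergodic and \eqref{diff} holds.
\end{theorem}
\begin{proof}
Necessity is Lemma \ref{necessary}. Conversely, the conditions imply that $\tau$ and each $T_i$ are ergodic. Let $Y$ be as in Lemma \ref{reduce}, and let $r$ be its number of components.

By \eqref{residue} and Theorem \ref{nil}(i) and (ii), for every $y\in Y$ the sequence $\tau^{p(rn+j)}y$ is equidistributed in the component of $\tau^{p(j)}y$. So for continuous $F$, the averages of $F(\tau^{p(n)}y)$ converge everywhere to a function that is constant on each component. This function equals $\int F$ almost everywhere, because $\tau^{p(n)}$ is ergodic. Hence it equals $\int F$ everywhere, and Lemma \ref{reduce} applies.
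\end{proof}

It remains to prove Theorem \ref{intro3}.

\begin{theorem}
The tuple $(T_1^{p_1(n)},\dots,T_d^{p_d(n)})$ is jointly ergodic if and only if \eqref{diff} holds and \eqref{je} holds whenever each $f_i$ is a quasi-eigenfunction of a positive power of $T_i$.
\end{theorem}
\begin{proof}
Necessity follows from Lemma \ref{necessary}. Suppose that the two conditions hold. Invariant functions of modulus one are quasi-eigenfunctions, so each $T_i$ is ergodic.

Let $Y_i$ be as in Lemma \ref{reduce}, and let $r$ be a common multiple of their numbers of components. Let $A_i$ be the disjoint union of the tori $C^{\rm ab}$, where $C$ runs over the components of $Y_i$. By Theorem \ref{nil}(ii), $T_i^r$ acts on each of these tori by a unipotent affine map. Let $z_n(x)$ be the image of \eqref{orbit} in $A=A_1\times\dots\times A_d$.

By \eqref{residue}, each sequence $n\mapsto z_{rn+j}(x)$ stays in one torus of $A$, where it is given by real polynomials modulo $1$. By Weyl's theorem it has a limit distribution. Moreover, it is either equidistributed in that torus or confined to a closed null set.

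Consider the functions on $A_i$ that agree on each torus with a character or with the negative of a character. They are quasi-eigenfunctions of $T_i^r$, there are countably many of them, and their span is dense in $C(A_i)$. Our hypothesis therefore shows that $z_n(x)$ is equidistributed in $A$ for almost every $x$.

For such $x$, no sequence $z_{rn+j}(x)$ can be confined to a closed null set, so each is equidistributed in its torus. By Theorem \ref{nil}(iii), each sequence $y_{rn+j}(x)$ is equidistributed in a component of $Y$. The components of $Y$ correspond to the tori of $A$, so they are visited with the correct frequencies. Thus $y_n(x)$ is equidistributed in $Y$, and Lemma \ref{reduce} completes the proof.
\end{proof}

\end{document}
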